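\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
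\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\newcommand{\introheading}[1]{\par\smallskip\noindent\textbf{#1.} }
\allowdisplaybreaks

\title[Desingularization in arbitrary codimension]{Desingularization of minimal surfaces\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a desingularization theorem for minimal surfaces in Riemannian manifolds of any dimension, with no symmetry assumption. A nondegenerate minimal surface whose sheets meet in two suitable pairs along closed curves is a limit of smooth embedded minimal surfaces. This includes two minimal surfaces crossing along a curve, as well as junctions that do not exist in codimension one. The handles are modeled on Scherk towers in $\R^4$, whose only bounded Jacobi fields are shown to be translations. As an application, the union of any Hoffman--Osserman annulus with nonzero flux and the plane of any of its ellipses is desingularized by complete embedded minimal surfaces with three ends and every sufficiently large genus.
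\end{abstract}

\maketitle

\section{Introduction}\label{intro}
As their genus tends to infinity, the Costa--Hoffman--Meeks surfaces \cite{C,HM1} approach the union of a catenoid and a plane, and their handles approach a singly periodic Scherk surface \cite{HM2}. Desingularization reverses this process: one starts from intersecting minimal surfaces and replaces the intersection by a row of small handles. In $\R^3$, Traizet \cite{T} did this for vertical planes, and Kapouleas \cite{K1} for coaxial catenoids and planes. Kapouleas also announced a theorem without symmetry in Riemannian three-manifolds and outlined its proof in \cite{K2}, where he remarked that it was unclear how to pass to higher dimensions.

Lee and Yeon recently took up the problem in higher codimension. Their substitutes for the catenoid are the minimal annuli of total curvature $-4\pi$, classified by Hoffman and Osserman \cite[Proposition 6.6]{HO}. These are foliated by ellipses, and the question is whether the union of such an annulus and the plane of one of its ellipses can be desingularized. For the Lagrangian catenoid in $\R^4$ they proved uniqueness and nonexistence results under symmetry assumptions \cite{LY1,LY2}. For the circle-foliated annuli in $\R^5$ and their waist planes they found explicit embedded surfaces of every genus $g\geq1$ with the expected ends and $4(g+1)$ symmetries \cite{LY3}. They also showed that the number of symmetries stays bounded when the ellipses are not circles, and they raised the question of finding local models for gluing constructions in higher codimension. The recent high-genus examples in $\mathbb S^4$ and $\mathbb S^5$ with singly periodic local models \cite{KKMS,HPO} are also highly symmetric.

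In this paper, we prove a general desingularization theorem in every codimension. A curve of intersection is not the right notion for this purpose, since in dimension at least four it disappears under perturbation. What persists is a curve along which four sheets meet in balance.

Let $N$ be a smooth Riemannian manifold of dimension $n\geq3$. A \emph{junction surface} is a smooth minimal immersion $f:\Sigma\to N$ of a possibly disconnected surface, whose boundary components are divided into two sets $\partial_0\Sigma$ and $\partial_1\Sigma$, such that:
\begin{itemize}
\item $f$ maps $\partial_1\Sigma$ as a four-sheeted covering onto a finite union $\Gamma$ of disjoint embedded closed curves, and embeds $\Sigma\setminus\partial_1\Sigma$ in $N\setminus\Gamma$;
\item the four inward unit conormals along $\Gamma$ satisfy $\nu_1+\nu_2+\nu_3+\nu_4=0$.
\end{itemize}
We call it \emph{paired} if the sheets can be split, continuously along $\Gamma$, into two unordered pairs so that conormals from different pairs are never opposite. Two minimal surfaces that meet along $\Gamma$ with distinct tangent planes are always paired: one pairs the two sheets of each surface. A component of $\Gamma$ is \emph{twisted} if going around it permutes the sheets by an odd permutation. Finally, a compact junction surface is \emph{nondegenerate} if the linearized problem, with $\partial_0\Sigma$ fixed and $\Gamma$ free to move, has only tangential solutions; see Section \ref{jac}.

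\begin{mainthm}
Let $f:\Sigma\to N$ be a compact, paired, nondegenerate junction surface. For every sufficiently large integer $m$, odd if $\Gamma$ has a twisted component, there is a smooth compact embedded minimal surface $M_m\subset N$ with boundary $f(\partial_0\Sigma)$ such that:
\begin{enumerate}
\item $M_m\to f(\Sigma)$ as varifolds, and smoothly with multiplicity one away from $\Gamma$;
\item the Euler characteristic of $M_m$ is that of $\Sigma$ minus $m(2n_0+n_1)$, where $n_0$ and $n_1$ count the untwisted and twisted components of $\Gamma$;
\item after dilation by $m$ about any point of $\Gamma$, the surfaces $M_m$ subconverge smoothly to a singly periodic minimal surface with wings in the directions $\nu_1,\dots,\nu_4$, namely the tower \eqref{tower} up to translation and scaling.
\end{enumerate}
\end{mainthm}

A sufficiently thin neighborhood of $\Gamma$ in $\Sigma$ is always nondegenerate, so every paired junction can be desingularized locally. For $n=3$, the theorem gives the desingularization announced in \cite{K2} for embedded double curves, with the handle numbers specified in (2). For $n\geq4$ we know of no earlier general result. It has the following consequence.

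\begin{cor}\label{open}
Every closed manifold of dimension at least four has a nonempty open set of smooth metrics, each of which admits closed embedded orientable minimal surfaces of every sufficiently large genus with uniformly bounded area. These converge to a varifold that is not an immersed surface.
\end{cor}

There is also a version for complete surfaces. We say that a junction surface in $\R^n$ with $\partial_0\Sigma=\emptyset$ has \emph{separated ends} if, outside a compact set, it consists of finitely many graphs of functions
\[
v_i(x)=b_i\log|x|+a_i+O(|x|^{-1})\in P_i^\perp
\]
over exterior domains in linear planes $P_i$, and if for $i\neq j$ either $P_i\cap P_j=0$ or $b_i-b_j\notin P_i+P_j$.

\begin{theorem}\label{complete}
Let $f:\Sigma\to\R^n$ be a paired junction surface with separated ends. Suppose that every Jacobi field whose normal part tends to zero at infinity has the same normal part as a Killing field of $\R^n$. Then, for $m$ as in the Main Theorem, there are complete embedded minimal surfaces $M_m$ of finite total curvature that satisfy \textup{(1)--(3)} and have exactly the same limiting tangent planes $P_i$.
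\end{theorem}

We verify this hypothesis for all Hoffman--Osserman annuli with nonzero flux, which form Case (1) of their classification. They are parametrized by
\begin{equation}\label{HO}
X(\zeta)=\Re\bigl(\bd e^{\zeta}+\bc e^{-\zeta}\bigr)+\alpha(\Re\zeta)\,\mathbf e,\qquad \zeta\in\C/2\pi i\Z,
\end{equation}
where $\mathbf e\in\R^n$ is a unit vector, $\alpha>0$, and $\bd,\bc\in\C^n$ are null vectors orthogonal to $\mathbf e$ with $2\,\bd\cdot\bc=\alpha^2$.

\begin{theorem}\label{annuli}
Let $\cC$ be any annulus \eqref{HO}, and let $P$ be the plane of any of its ellipses $\{\Re\zeta=\mathrm{const}\}$. For every sufficiently large $g$ there is a complete embedded orientable minimal surface of genus $g$, with three ends and total curvature $-4\pi(g+2)$, that has the same affine span and the same limiting tangent planes as $\cC\cup P$. These surfaces converge to $\cC\cup P$ as $g\to\infty$.
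\end{theorem}

This covers the ellipse-foliated annuli in $\R^4$ and $\R^5$ that were excluded in \cite{LY3}. Unlike \cite{LY3}, it requires large genus, and the middle end may have a small logarithmic growth. Theorem \ref{complete} does not apply to the Lagrangian catenoid and its waist plane, for which the dilation field decays at infinity. This agrees with the nonexistence result of \cite{LY2}.

\introheading{The local models}
The towers come from Scherk's surfaces by a complex rotation of the Weierstrass data. This deformation is classical \cite{HO}, and graphical pieces of such surfaces appear in work of H.~Lee \cite{L}. Like the surfaces of \cite{LY3}, the towers are embedded because they are graphs over a linear image of an embedded minimal surface in $\R^3$. We need to know all their bounded Jacobi fields, periodic or not. In $\R^3$ these can be studied through the Gauss map, following Montiel and Ros \cite{MR}, but in $\R^4$ the Jacobi equation is a coupled system. Using the comparison between the second variations of area and energy due to Ejiri and Micallef \cite{EM}, we show that the complex rotation changes the second variation by a perfect square.

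\introheading{Strategy of the proof}
Without symmetry, the handles can slide along $\Gamma$ at very little cost in area. Their spacing is fixed by a conservation law of the type familiar from Whitham's modulation theory \cite{W}, and this law allows us to solve the equation to all orders in $1/m$. Differentiating the resulting surfaces with respect to the position and the size of the handles gives two very accurate Jacobi fields. They serve as test functions in the linear estimate. One obstruction remains, corresponding to sliding all the handles together, and it vanishes at a critical point of the area.

\smallskip
Section \ref{pre} describes the linearized problem. Section \ref{towers} studies the towers, and Section \ref{approx} constructs the approximate solutions. The Main Theorem and Corollary \ref{open} are proved in Section \ref{main}, and Theorems \ref{complete} and \ref{annuli} in Section \ref{ends}.

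\section{Preliminaries}\label{pre}
\subsection{Jacobi fields on a junction surface}\label{jac}
We write $A$ for the second fundamental form, $H$ for its trace, and $L=\Delta^\perp+(\text{terms of order zero})$ for the Jacobi operator. For an arbitrary vector field $V$ along a surface, $LV$ means $L(V^\perp)$. The normal part of the derivative of $H$ in the direction $V$ is $LV+\nabla^\perp_{V^T}H$.

Let $e$ be a unit tangent of $\Gamma$ and $\mathbf k$ its curvature vector, and let $\perp_j$ denote the projection onto the normal space of the $j$th sheet. A \emph{variation} of $f$ is a vector field $V$ along $f$ that vanishes on $\partial_0\Sigma$ and has the same value $\xi$ on all four sheets along $\Gamma$. The derivative of $\nu_j$ in the direction $V$ is $(\nabla_{\nu_j}V)^{\perp_j}-\ip{\nabla_e\xi}{\nu_j}e$. Hence the derivative of $\sum\nu_j$ is
\begin{equation}\label{B}
BV:=\sum_j(\nabla_{\nu_j}V)^{\perp_j}=\sum_j\nabla^\perp_{\nu_j}V^\perp+\sum_j\ip{\mathbf k}{\nu_j}\ip{\xi}{\nu_j}\nu_j .
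\end{equation}
The second equality uses $A(\nu_j,\nu_j)=-\mathbf k+\ip{\mathbf k}{\nu_j}\nu_j$ and $\sum_jA(\nu_j,e)=0$; the latter follows by differentiating $\sum\nu_j=0$. A \emph{Jacobi field} is a variation with $LV=0$ and $BV=0$. Nondegeneracy means that $V^\perp=0$ for every Jacobi field.

The conormals of a paired junction are not all parallel, so $\xi\mapsto(\xi^{\perp_j})_j$ is injective on the normal bundle of $\Gamma$. Let $E$ be its image. A normal field $u$ vanishing on $\partial_0\Sigma$ is the normal part of a variation exactly when its four boundary values $(u_j)_j$ lie in $E$. By \eqref{B}, $BV$ depends only on $u=V^\perp$, and
\begin{equation}\label{QSigma}
Q_\Sigma(u,u')=-\int_\Sigma\ip{Lu}{u'}-\int_\Gamma\ip{Bu}{\xi'}
\end{equation}
is symmetric. It equals $\int\ip{\nabla^\perp u}{\nabla^\perp u'}$ plus interior and boundary terms of order zero. On a thin neighborhood of $\Gamma$ with fixed outer boundary it is positive, by the Poincar\'e and trace inequalities.

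\begin{lemma}\label{outer}
Let $f$ be compact, paired and nondegenerate. For any smooth normal fields $h$ on $\Sigma$ and $b$ on $\Gamma$, there is a smooth variation with $LV=h$ and $BV=b$.
\end{lemma}
\begin{proof}
The adjoint of $\xi\mapsto(\xi^{\perp_j})_j$ is $(u_j)_j\mapsto\sum u_j$. It is onto and has kernel $E^\perp$. After identifying the four sheets near $\Gamma$, we therefore have a Dirichlet condition on the $E^\perp$-component of $u$ and a Robin condition on its $E$-component. This is the self-adjoint elliptic problem associated with $Q_\Sigma$, and its kernel is trivial.
\end{proof}

\subsection{Area and energy}
Let $V=u+U$ be the decomposition of a vector field along a minimal surface in $\R^n$ into normal and tangential parts. Let $A_u$ be the shape operator in the direction $u$, and let $\Xi(V)$ be the trace-free symmetric part of the endomorphism $(dV)^T=\nabla U-A_u$. Then
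\begin{equation}\label{EM}
|\nabla^\perp u|^2-|A_u|^2=|dV|^2-2|\Xi(V)|^2-\dv\bigl(2A_uU+U\dv U-\nabla_UU\bigr);
\end{equation}
compare \cite{EM}. Indeed, $|dV|^2-2|\Xi(V)|^2=|\nabla^\perp u+A(\cdot,U)|^2+2\det(\nabla U-A_u)$, and one expands this using the Gauss and Codazzi equations. We write $Q(u)$ for the integral of the left side of \eqref{EM}. For a tangent field, $\Xi(U)$ depends only on the conformal structure.

\section{Scherk Towers and Their Jacobi Fields}\label{towers}
\subsection{The towers}\label{deftower}
Let $e\in\R^n$ be a unit vector and let $\nu_1,\dots,\nu_4\in e^\perp$ be unit vectors with zero sum, paired as $\{\nu_1,\nu_2\}$ and $\{\nu_3,\nu_4\}$. The vectors
\[
p_0=\tfrac12(\nu_1+\nu_2),\qquad p_1=\tfrac12(\nu_1+\nu_3),\qquad p_2=\tfrac12(\nu_1+\nu_4)
\]
are mutually orthogonal, and $\sum|p_i|^2=1$. The pairing condition says that $p_1,p_2\neq0$, and it implies that the $\nu_j$ are distinct. Define $\varphi\in(0,\pi/2)$ by $\tan\varphi=|p_1|/|p_2|$ and put $a=e^{i\varphi}$. On $S=\widehat\C\setminus\{\pm a,\pm\bar a\}$, set
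\begin{gather*}
w=h_0+it=\log\frac{a^2z^2-1}{z^2-a^2},\\
h_1=\log\left|\frac{(z+a)(z+\bar a)}{(z-a)(z-\bar a)}\right|,\qquad
h_2=\log\left|\frac{(z+a)(z-\bar a)}{(z-a)(z+\bar a)}\right|.
\end{gather*}
Let $T\to S$ be the cyclic cover on which $t$ is single-valued, and let $\ft$ be the deck transformation with $t\circ\ft=t+2\pi$. The \emph{tower} is
\begin{equation}\label{tower}
Y=h_0p_0+h_1p_1+h_2p_2+te:\ T\to\R^n .
\end{equation}
We have
\[
2\partial\bigl(h_1\sin\varphi,\ h_2\cos\varphi,\ t\bigr)=-2\sin2\varphi\,\frac{\bigl(z^2-1,\ i(z^2+1),\ 2z\bigr)}{(z^2-a^2)(z^2-\bar a^2)}\,dz .
\]
Thus $Y^0=h_1p_1+h_2p_2+\sqrt{1-|p_0|^2}\,te$ is a classical singly periodic Scherk surface, with Gauss map $z$. Since $(\partial h_0)^2+(\partial t)^2=0$, the harmonic map $Y$ is also conformal. It is an embedding because its linear image $Y^0$ is one.

Put $\rho=|h_0|$. The set $\{\rho\geq1\}\subset T$ consists of four \emph{wings} with coordinates $(\rho,t)$. On the $j$th wing, $Y=\rho\nu_j+te+\mathrm{const}+O(e^{-\rho})$. The involution $z\mapsto-z$ lifts to an involution $\fj$ of $T$ that preserves $w$ and reverses the signs of $h_1,h_2$. The map $w$ identifies $T/\fj$ with $\C$.

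\subsection{Bounded Jacobi fields}
We complexify all fields and extend quadratic forms to Hermitian ones. Fix $q\in\R$. Call a field $V$ on $T$ \emph{admissible} if $V\circ\ft=e^{iq}V$, $V$ is bounded, and $dV$ decays exponentially in $\rho$ with all derivatives. Hermitian expressions in admissible fields descend to $S$, and we integrate them there. On the wings, $L$ differs from the flat Laplacian by exponentially decaying terms. Separation of variables therefore shows that a bounded Jacobi field with $u\circ\ft=e^{iq}u$ is admissible.

\begin{lemma}\label{scherk}
Let $u$ be an admissible function, viewed as a normal field on the Scherk surface $Y^0$ in $\R^3$. If $u\circ\fj=-u$, then $Q(u)\geq0$. If $u$ is a Jacobi field, then it is the normal part of a constant vector.
\end{lemma}
\begin{proof}
In the round metric of the $z$-sphere, $Q(u)=\int(|du|^2-2|u|^2)$. The punctures lie on the equator. So each open hemisphere lifts to $T$, and $\fj$ acts on the lift as the rotation by $\pi$. On each hemisphere, expand $u$ in a Fourier series in the longitude. On the sum of the nonzero modes we have $Q\geq0$, with equality only for linear functions. This follows by even reflection from the Poincar\'e inequality on the sphere. An odd $u$ has no zero mode, which proves the first claim.

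If $u$ is a Jacobi field, then $Q(u)=0$. Its zero mode on each hemisphere is a regular rotationally invariant solution, hence a multiple of the height function, and it contributes nothing to $Q$. So $u$ is a linear function of the Gauss map on one lifted hemisphere, and therefore on all of $T$ by unique continuation.
\end{proof}

\begin{prop}\label{liouville}
Every bounded Jacobi field on the tower $Y:T\to\R^n$ is the normal part of a constant vector.
\end{prop}
\begin{proof}
\emph{Step 1: admissible Jacobi fields.} The components of a Jacobi field $u$ orthogonal to $p_0,p_1,p_2,e$ are harmonic, hence constant by integration by parts. We discard them. If $p_0=0$, Lemma \ref{scherk} now applies, so assume $p_0\neq0$.

Consider pairs $(V,\mu)$, where $V=v_0p_0+v_1p_1+v_2p_2+ve$ is admissible and $\mu$ is an exponentially decaying field of trace-free symmetric endomorphisms with the same multiplier $e^{iq}$. Define
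\begin{equation}\label{H}
\cH_Y(V,\mu):=\int_S\Bigl(|dV-dY\circ\mu|^2-\tfrac12|dY\circ\mu|^2\Bigr)
=Q(V^\perp)+\frac12\int_S|\mu-2\Xi(V)|^2 ,
\end{equation}
where the equality follows from \eqref{EM}. The first integral uses only the conformal structure of $S$. By the second expression, $(V,\mu)$ lies in the null space of $\cH_Y$ exactly when $V^\perp$ is a Jacobi field and $\mu=2\Xi(V)$. The same statements hold for $Y^0$.

Put $V^0=v_1p_1+v_2p_2+\sqrt{1-|p_0|^2}\,ve$ and $\eta=dt\circ\mu$. Since $dt=*dh_0$ and $\mu$ anticommutes with the complex structure, $dh_0\circ\mu=*\eta$. Comparing components gives
\[
\cH_Y(V,\mu)-\cH_{Y^0}(V^0,\mu)=|p_0|^2\int_S\bigl(|dv-\eta|^2+|dv_0-*\eta|^2-|\eta|^2\bigr).
\]
Since $\int_S\ip{dv}{*dv_0}=0$, this becomes
\begin{equation}\label{square}
\cH_Y(V,\mu)=\cH_{Y^0}(V^0,\mu)+|p_0|^2\int_S|\beta|^2,\qquad \beta:=dv-\eta-*dv_0 .
\end{equation}

Now take $(V,\mu)=(u,2\Xi(u))$. We claim that $\beta=0$. Let $\varrho$ be the rotation by $\pi$ in the plane of $p_1,p_2$, so that $Y\circ\fj=\varrho Y$. By linearity we may assume $u\circ\fj=\pm\varrho u$. If the sign is negative, the normal component of $V^0$ is an odd function. Then $\cH_{Y^0}(V^0,\mu)\geq0$ by Lemma \ref{scherk}, and \eqref{square} gives $\beta=0$.

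If the sign is positive, $\beta$ is invariant under $\fj$. Varying $v$ and $v_0$ in \eqref{H} shows that $dv-\eta$ and $dv_0-*\eta$ are coclosed. Hence
\[
\beta=(dv-\eta)-*dv_0=dv-*(dv_0-*\eta)
\]
is both coclosed and closed. It descends to a harmonic form on the $w$-plane, since it is square integrable near the branch values. Its coefficients are bounded harmonic functions on $\C$ that tend to zero as $|\Re w|\to\infty$. So again $\beta=0$.

By polarizing \eqref{square}, we see that $(V^0,\mu)$ lies in the null space of $\cH_{Y^0}$. By Lemma \ref{scherk}, $V^0=dY^0(U)+\mathrm{const}$ for an admissible tangent field $U$, and $\mu=2\Xi(U)$. Thus $(V-dY(U),0)$ lies in the null space of $\cH_Y$. By \eqref{H}, $V-dY(U)$ is constant.

\emph{Step 2: bounded Jacobi fields are periodic.} For $e^{iq}\neq1$, let $L_q$ be $L$ acting on square integrable fields with multiplier $e^{iq}$. It is self-adjoint, and it is Fredholm because the limiting operator on the ends is invertible. By Step 1 it has no kernel. Locally in $q$, it is therefore invertible also on spaces with a small exponential weight in $\rho$. After conjugation by $e^{iqt/2\pi}$, the inverse depends smoothly on $q$.

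Let $\phi$ be a smooth compactly supported normal field on $T$, and let $g\in C_c^\infty(0,2\pi)$. Put $\phi_q=\sum_{l\in\Z}e^{-iql}\phi\circ\ft^l$ and $G=\int g(q)L_q^{-1}\phi_q\,dq$. Then $G$ decays exponentially in $\rho$ and faster than any power in $t$, and
\[
LG=\sum_l\hat g(l)\,\phi\circ\ft^l,\qquad \hat g(l)=\int g(q)e^{-iql}\,dq .
\]
If $u$ is a bounded Jacobi field, the bounded sequence $c_l=\int_T\ip{\phi\circ\ft^l}{u}$ thus satisfies $\sum\hat g(l)c_l=0$ for every such $g$. So the distribution $\sum c_le^{-iql}$ is supported at $q=0$. It follows that $c_l$ is a polynomial in $l$, hence constant. As $\phi$ was arbitrary, $u\circ\ft=u$, and Step 1 applies.
\end{proof}

\subsection{The flux of the dilation field}
For normal fields $u,u'$, let $\omega(u,u')=\ip{u}{\nabla^\perp u'}-\ip{u'}{\nabla^\perp u}$. This $1$-form is coclosed when both are Jacobi fields. Set
\[
\kappa=\int_S|e^\perp|^2\,dA=\int_S(1-|\nabla t|^2)\,dA\in(0,\infty).
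\]

\begin{lemma}\label{flux}
For any translate $\widetilde Y$ of $Y$, the form $\omega=\omega(e^\perp,\widetilde Y^\perp)$ descends to $S$, and $\int_S\omega(\nabla t)\,dA=-2\kappa$.
\end{lemma}
\begin{proof}
Put $x=\widetilde Y-te$ and $F=\ip{J\nabla t}{\widetilde Y}=\ip{J\nabla t}{x}$, where $J$ is the complex structure. Both are periodic. We have $\nabla e^T=A_{e^\perp}$, $\nabla\widetilde Y^T=I+A_{\widetilde Y^\perp}$, and
\[
\omega=\ip{A_{\widetilde Y^\perp}\,\cdot}{e^T}-\ip{A_{e^\perp}\,\cdot}{\widetilde Y^T}.
\]
Shape operators anticommute with $J$, so $\omega=dt-dF\circ J$. Let $\mathbf n$ be the outer conormal of $\{\rho\leq R\}\subset S$. As $R\to\infty$,
\[
\int_{\rho\leq R}dF(J\nabla t)=\oint F\ip{J\nabla t}{\mathbf n}=\oint\ip{x}{\mathbf n}+o(1)=\int_{\rho\leq R}(2-|\nabla t|^2)+o(1).
\]
Subtracting this from $\int_{\rho\leq R}|\nabla t|^2$ gives the result.
\end{proof}

\section{Approximate Solutions}\label{approx}
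In this section and the next, $f$ is as in the Main Theorem. We embed a neighborhood of $f(\Sigma)$ in $N$ isometrically in a Euclidean space and let $\Pi$ be the nearest point projection onto $N$. The components of $\Gamma$ are treated in the same way, so we describe the construction along one of them.

\subsection{The underlying surface}
Let $k=1$ if the component is twisted, and $k=2$ otherwise. The tower determined by the conormals defines a smooth positive function $\kappa$ on $\Gamma$. Choose a parametrization $\gamma:\R/\pi k\Z\to\Gamma$, with $\gamma'(\sigma)=\ell(\sigma)e$ and $\ell>0$, such that
\begin{equation}\label{spacing}
\ell^2\kappa\ \text{ is constant.}
\end{equation}
On each sheet choose collar coordinates $(\sigma,r)$, $0\leq r\leq2r_0$, with $f(\sigma,0)=\gamma(\sigma)$ and $\partial_rf(\sigma,0)=\ell\nu_j$.

Next we put all the towers on one surface. The relabelings of the sheets that preserve the pairing are generated by $(12)(34)$, $(13)(24)$ and $(34)$. They are realized on the towers by
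\[
z\mapsto-z,\qquad z\mapsto\bar z,\qquad (z,\varphi)\mapsto(i/z,\ \pi/2-\varphi).
\]
The first two preserve $t$ modulo $2\pi$, and the third adds $\pi$ to it. Lift $\partial_\varphi$ to a vector field on the family of surfaces $S$ that annihilates $w$ on $\{\rho\geq1\}$, and make it equivariant by averaging. Its flow identifies every tower with the one for $\varphi=\pi/4$. From now on $S$, $T$ and $\rho$ refer to this fixed model, $y$ denotes a point of it, and $\theta$ denotes its function $t$. On every tower, $t-\theta$ is periodic and vanishes on the wings.

Let $Y_\sigma:T\to T_{\gamma(\sigma)}N$ be $\ell(\sigma)$ times the tower \eqref{tower}. Then $Y_\sigma-\theta\gamma'(\sigma)$ is a smooth function on the mapping torus
\[
\mathcal S=(\R\times S)\big/\bigl((\sigma,y)\sim(\sigma+\pi k,\mathfrak gy)\bigr),
\]
where $\mathfrak g$ realizes the monodromy and $\theta\circ\mathfrak g\equiv\theta+\pi k$ modulo $2\pi$.

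Let $\tau=1/m$ and $c\in\R$. We define $M_{\tau,c}$ by gluing
\[
\{(\sigma,y)\in\mathcal S:\ \tau\rho(y)\leq2r_0,\quad \theta(y)\equiv(\sigma-c)/\tau \pmod{2\pi}\}
\]
to $\Sigma\setminus\{r<\tau\}$ by $r=\tau\rho$. The congruence is well defined because $km\equiv k$ modulo $2$. The surface contains $km/2$ periods of the tower, each of Euler characteristic $-2$, and it is unchanged when $c$ increases by $2\pi\tau$. Locally $y$ is a coordinate on it and $\sigma=\tau\theta(y)+c$. Its exterior derivative is thus
\[
D=d_y+\tau\,d\theta\wedge\partial_\sigma .
\]
We express tensors in \emph{rescaled frames}: fixed local frames on $\{\rho\leq2\}$, the frame $\partial_\rho,\partial_\theta$ on the wings, and $\tau$ times fixed local frames on the rest of $\Sigma$.

\subsection{Two-scale functions}\label{profiles}
Call a function on $S$ or $\mathcal S$ \emph{decaying} if all its derivatives, including those in any parameters, are $O(e^{-\delta\rho})$ for every $\delta<1$. Fix a cutoff $\chi(\rho)$ equal to $0$ for $\rho\leq1$ and to $1$ for $\rho\geq2$. Here $\tau\in[0,\tau_0]$ is a continuous parameter.

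Let $\cI$ be the space of smooth decaying functions on $[0,\tau_0]\times\mathcal S$ that vanish where $\tau\rho\geq r_0$. The last condition can always be arranged by a cutoff, which does not change the Taylor series in $\tau$. Let $\cA$ be the space of functions
\[
F=\chi(\rho)F^o(\tau,\sigma,\tau\rho)+F^i(\tau,\sigma,y),\qquad F^o\in C^\infty([0,\tau_0]\times\Sigma),\quad F^i\in\cI,
\]
with $F=F^o$ outside the collar. Such a function restricts to every $M_{\tau,c}$. Its \emph{outer limit} is $F^o(0,\cdot)$, and its \emph{inner limit} is its value at $\tau=0$ for fixed $(\sigma,y)$. By Taylor's formula, $\cA$ is closed under composition with smooth functions, $\cI$ is an ideal in it, and $F\in\tau\cA$ if both limits vanish. In rescaled frames, $D\cA\subset\cI+\tau\cA$.

Let $\cP\subset\cA$ consist of the functions whose inner limit is independent of $y$. For $F\in\cP$, write $F=F_0(\sigma)+\tau F_1(\sigma,y)+O(\tau^2)$ at fixed $(\sigma,y)$. We call
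\[
\widehat F_\sigma=\theta F_0'(\sigma)+F_1(\sigma,\cdot)
\]
the \emph{blow-up} of $F$. Then $\tau^{-1}DF\in\cA$, with inner limit $d\widehat F_\sigma$. On the $j$th wing,
\begin{equation}\label{match}
F_1=\rho\,\partial_rF^o(0,\sigma,0)+o_j(\sigma)+(\text{decaying}),
\end{equation}
where $o_j=\partial_\tau F^o(0,\sigma,0)$. Conversely, suppose that we are given a function on $\Sigma$ with the same value $F_0$ on the four sheets along $\Gamma$, and a function $F_1$ related to it by \eqref{match}. These data come from an element of $\cP$: extend the $o_j$ over the collar, add $\tau o_j$ to the given function to obtain $F^o$, and let $F^i$ be $(1-\chi)F_0$ plus $\tau$ times the decaying remainder.

An \emph{approximate surface} is an $N$-valued $X\in\cP$ that has outer limit $f$, equals $f$ on $\partial_0\Sigma$, and whose blow-ups are translates of the $Y_\sigma$. One is obtained by applying the preceding construction to $f$ and $Y_\sigma$ and composing with $\Pi$.

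For small $\tau$, the metric induced by $X$, divided by $\tau^2$, has coefficients in $\cA$ and is uniformly positive in rescaled frames. The vector $\tau H$ is linear in $D(\tau^{-1}DX)$, with coefficients that are smooth functions of $X$ and $\tau^{-1}DX$. Hence
\[
H(X)\in\cR:=\tau^{-1}\cI+\cA .
\]
The \emph{principal part} of $\tau^{-1}F^i+\chi F^o\in\cR$ is the pair $(F^i,F^o)|_{\tau=0}$. It vanishes exactly on $\tau\cR$, and if its first entry vanishes, the function is bounded. For any $N$-valued element of $\cP$ near $X$, the principal part of $H$ consists of the mean curvatures of the blow-ups and of the outer limit. In particular, $H(X)\in\tau\cR$.

For vector-valued $V\in\cP$, put $\cL V=\partial_\eps H(\Pi(X+\eps V))|_{\eps=0}\in\cR$. Taylor's formula in $\eps$ gives
\begin{equation}\label{taylor}
H(\Pi(X+\tau^lV))-H(X)-\tau^l\cL V\in\tau^{2l}\cR\qquad(l\geq1).
\end{equation}

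\begin{lemma}\label{cell}
Let $V_0$ be a variation of $f$, and let $h$ be a decaying field on $\mathcal S$ normal to the towers $Y_\sigma$. Suppose that
\begin{equation}\label{compat}
\int_Sh(\sigma,\cdot)\,dA=2\pi\ell\,BV_0\qquad\text{for every }\sigma .
\end{equation}
Then there is $V\in\cP$ with outer limit $V_0$, vanishing on $\partial_0\Sigma$, such that $\cL V$ has principal part $(h,LV_0)$. The construction is local in $\sigma$ and depends smoothly on parameters.
\end{lemma}
\begin{proof}
Fix $\sigma$, and let $L_\sigma$ be the Jacobi operator of $Y_\sigma$. Put $\zeta=\nabla_\sigma V_0$, and let $v_j=\nabla_rV_0$ on the $j$th sheet, both at $r=0$. It suffices to find $W:S\to T_{\gamma(\sigma)}N$ with
\begin{equation}\label{cellpb}
L_\sigma(\theta\zeta+W)=h,\qquad W=\rho v_j+\mathrm{const}+(\text{decaying})\ \text{ on the $j$th wing}.
\end{equation}
Indeed, by \eqref{match} we can then choose $V$ so that the part of $\widehat V_\sigma$ tangent to $N$ is $\theta\zeta+W$. The derivative of the blow-up of $\Pi(X+\eps V)$ is this field plus an infinitesimal rigid motion, which comes from the turning of $TN$ and does not affect the mean curvature.

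Let $W_0=\chi\rho v_j$ on the $j$th wing. The integral over $S$ of the mean curvature vector of $Y_\sigma+\eps(\theta\zeta+W_0)$ is its total flux at the ends, namely $2\pi|\ell e+\eps\zeta|\sum\nu_j(\eps)$. Here $\ell\nu_j'(0)=v_j^{\perp_j}-\ip{\zeta}{\nu_j}e$. Differentiating gives
\[
\int_SL_\sigma(\theta\zeta+W_0)\,dA=2\pi\sum_jv_j^{\perp_j}=2\pi\ell\,BV_0 .
\]
So $h'=h-L_\sigma(\theta\zeta+W_0)$ is decaying and orthogonal to all translations.

The Gauss map of the tower extends across the punctures. After a conformal change, $L_\sigma$ is therefore a smooth self-adjoint elliptic operator on the sphere, and $h'$ belongs to $L^p$ for every $p<2$. By Proposition \ref{liouville}, the kernel consists of the translations. Thus $L_\sigma u=h'$ has a solution that lies in $W^{2,p}$ for every $p<2$. It is H\"older continuous with every exponent less than one, so by interior estimates it is a constant plus a decaying term on each wing. We normalize $u$ to be orthogonal to the translations with respect to $(1-\chi)dA$, and put $W=W_0+u$. This choice is invariant under relabeling. It is smooth in $\sigma$ because the kernel has constant dimension $n$.
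\end{proof}

\subsection{A conservation law}
Since $BV_0$ is normal to $\Gamma$, condition \eqref{compat} requires $\int_S\ip{h}{e}\,dA=0$. The next lemma controls this obstruction. On the collar, decompose
\begin{equation}\label{defZ}
\partial_\sigma X=\tau^{-1}DX(U)+Z,
\end{equation}
where $U$ is a vector field in the variable $y$ and $Z$ is normal. On the wings, $\tau^{-1}DX(\partial_\theta)-\partial_\sigma X=\tau^{-1}\partial_\theta X\in\cI$. Hence $Z\in\cI$, and $U-\partial_\theta\in\cI$ on the wings. Let $\varpi=\tau^{-2}dA$ be the rescaled area form, and define
\[
\cE(\tau,\sigma)=\int_S\bigl(d\theta(U)-1\bigr)\varpi .
\]
This function is smooth up to $\tau=0$ and periodic in $\sigma$. It is defined for every $N$-valued element of $\cP$ near an approximate surface, and $\cE(0,\sigma)$ depends only on $d\widehat X_\sigma$.

\begin{lemma}\label{law}
We have $\partial_\sigma\cE=\int_S\ip{H}{Z}\varpi$. If $\widehat X_\sigma$ is a translate of $\ell$ times a tower, then $\cE(0,\sigma)=-\ell^2\kappa$.
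\end{lemma}
\begin{proof}
Apply the first variation formula to the local family $y\mapsto X(\tau,\tau\theta(y)+c,y)$ with parameter $c$. It gives
\[
\partial_\sigma\varpi+\ip{H}{Z}\varpi=\tau^{-1}D(\iota_U\varpi)=\tau^{-1}d_y(\iota_U\varpi)+\partial_\sigma\bigl(d\theta(U)\varpi\bigr).
\]
Integrate over $\{\tau\rho\leq r_0\}\subset S$. The boundary term vanishes because $U=\partial_\theta$ there, and the first claim follows. For the second, $U$ is the tangential part of $\ell e$ at $\tau=0$. So $\cE(0,\sigma)=\ell^2\int_S(\ip{\nabla\theta}{\nabla t}-1)\,dA$, computed on the unscaled tower. We may replace $\theta$ by $t$, since $t$ is harmonic and $\theta-t$ has compact support in $S$.
\end{proof}

\begin{prop}\label{formal}
There is an approximate surface $X$ with $H(X)\in\tau^l\cR$ for every $l$.
\end{prop}
\begin{proof}
Suppose that $H(X)\in\tau^l\cR$ with $l\geq1$. Let $(h^i,h^o)$ be the principal part of $\tau^{-l}H$; its entries are normal to $Y_\sigma$ and to $f$. The inner limit of $Z$ is $\ell e^\perp$, so Lemma \ref{law} gives
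\begin{equation}\label{obstr}
\partial_\sigma\cE=\tau^{l-1}\Theta(\sigma)+O(\tau^l),\qquad \Theta(\sigma):=\int_S\ip{h^i}{\ell e}\,dA .
\end{equation}
We first arrange that $\Theta=0$. By \eqref{spacing}, $\cE(0,\sigma)$ is a negative constant $\cE_0$. Hence $\Theta=0$ automatically if $l=1$.

Let $l\geq2$. By \eqref{obstr}, $\Theta$ has mean zero, so there is a periodic function $\psi$ with $2\cE_0\psi''=-\Theta$. Let $\Phi_\eps$ be a family of diffeomorphisms of $\Sigma$, supported in the collar, with $\Phi_0=\mathrm{id}$ and $\Phi_\eps(\sigma,r)=(\sigma+\eps\psi,(1+\eps\psi')r)$ near $r=0$. The outer limits $f\circ\Phi_\eps$ and the blow-ups $(1+\eps\psi')Y_{\sigma+\eps\psi}$ satisfy \eqref{match}. They therefore come from a smooth $N$-valued family $X_\eps\in\cP$. These outer limits and blow-ups are minimal, and for $X_\eps$ we have $\cE(0,\sigma)=(1+\eps\psi')^2\cE_0$.

Put $V=\partial_\eps X_\eps|_{\eps=0}$. To first order in $\eps$, the families $X_\eps$ and $\Pi(X+\eps V)$ have the same outer limits and, up to translation, the same blow-ups. Thus $\cL V\in\tau\cR$. Replace $X$ by $\Pi(X+\tau^{l-1}V)$. Since $2l-2\geq l$, we still have $H\in\tau^l\cR$ by \eqref{taylor}, while $\cE$ changes by $2\tau^{l-1}\cE_0\psi'+O(\tau^l)$. By \eqref{obstr}, the new surface has $\Theta=0$.

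Now let $(h^i,h^o)$ refer to a surface with $\Theta=0$. Lemma \ref{outer} gives a variation with $LV_0=-h^o$ and $2\pi\ell BV_0=-\int_Sh^i\,dA$. Lemma \ref{cell} gives $V\in\cP$ such that $\cL V$ has principal part $-(h^i,h^o)$. By \eqref{taylor}, the approximate surface $\Pi(X+\tau^lV)$ has $H\in\tau^{l+1}\cR$.

The $l$th step changes $X$ by an element of $\tau^{\max(l-1,1)}\cP$. We sum the outer and inner corrections by Borel's lemma and compose with $\Pi$.
\end{proof}

\section{Proof of the Main Theorem}\label{main}
Fix $X$ as in Proposition \ref{formal}. We give $M=M_{\tau,c}$ the induced metric and write $L_\tau$ for its Jacobi operator. The notation $O(\tau^\infty)$ means a bound by every power of $\tau$, for all derivatives. All estimates are uniform in $c$. There is one parameter $c$ and one field $Z$ for each component of $\Gamma$. The fields $Z$ have disjoint supports, and $u\perp Z$ means that $u$ is $L^2$-orthogonal to each of them. Note that $\int|Z|$ and $\int|Z|^2$ are comparable to $\tau$.

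\subsection{Two approximate Jacobi fields}
The field $Z$ is the normal velocity of the surfaces as $c$ varies, so $L_\tau Z=O(\tau^\infty)$. Let $Z_1=(\partial_\tau X)^\perp$, where on the collar the derivative is taken at fixed $(\sigma,y)$. For $\rho\geq2$ we have $X^i\in\tau\cI$ and
\[
\partial_\tau X-\tau^{-1}\rho\,DX(\partial_\rho)=\partial_\tau X^o+\partial_\tau X^i-\tau^{-1}\rho\,\partial_\rho X^i .
\]
Hence $Z_1$ is globally defined and belongs to $\cA$. The normal velocity of $y\mapsto X(\tau,\tau\theta+c,y)$ as $\tau$ varies is $\theta Z+Z_1$. Therefore $L_\tau(\sigma Z+\tau Z_1)=O(\tau^\infty)$ for local branches of $\sigma$, that is,
\begin{equation}\label{Z1}
G:=2\nabla^\perp_{\nabla\sigma}Z+(\Delta\sigma)Z=-\tau L_\tau Z_1+O(\tau^\infty).
\end{equation}
The inner limits of $Z$ and $\theta Z+Z_1$ are $\ell e^\perp$ and the dilation field $\widehat X_\sigma^\perp$.

\subsection{The linear estimate}
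Let $\sd=\tau(1+\rho)$ on the collar, extended by a constant to the rest of $M$. It is comparable to $\tau+\operatorname{dist}(X,\Gamma)$.

\begin{prop}\label{linear}
There is $C$ such that, for all large $m$, every normal field $u$ with $u\perp Z$ and $u=0$ on $\partial M$ satisfies
\[
\sup_M\sd^{1/2}|u|\leq C\sup_M|L_\tau u| .
\]
\end{prop}
\begin{proof}
Otherwise there is a sequence with $\tau\to0$, $\sup\sd^{1/2}|u|=1$ and $\sup|L_\tau u|\to0$. We pass to subsequences without comment. The functions $\sd^{-1/2}$ are uniformly integrable on $M$.

\emph{Step 1: $u\to0$ where $\sd$ is bounded below.} By elliptic estimates, $u$ converges locally uniformly on $\Sigma\setminus\partial_1\Sigma$ to some $u_\infty$. Given a smooth normal field $h$ on $\Sigma$, solve $LV_0=h$, $BV_0=0$, and apply Lemma \ref{cell} with zero inner datum. For the resulting $V$, the field $L_\tau V$ is uniformly bounded and converges to $h$ away from $\Gamma$. Hence
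\[
\int_\Sigma\ip{u_\infty}{h}=\lim\int_M\ip{u}{L_\tau V}=\lim\int_M\ip{L_\tau u}{V}=0 ,
\]
and $u_\infty=0$.

\emph{Step 2: $\sd^{1/2}|u|\to0$ along points where $R:=\sd$ satisfies $R\to0$ and $R/\tau\to\infty$.} Let $\sigma_0$ be the $\sigma$-coordinate of such a point. Substitute $\sigma=\sigma_0+R\sigma'$, $r=Rr'$ and $\tau=R\tau'$, and dilate $N$ by $1/R$ about $\gamma(\sigma_0)$. We have $X=\gamma+\chi(X^o-\gamma)+\tau F$ with $F\in\cI$, and $X^o-\gamma$ vanishes at $\tau=r=0$. So on bounded sets of $(\sigma',r')$, the rescaled map is an approximate surface in the primed variables, and it depends smoothly on $(\sigma_0,R)$ up to $R=0$. For $R=0$ its outer limit consists of four half-planes. The fields $R^{1/2}u$ converge on the open half-planes to a harmonic normal field $u_\infty$ with $|u_\infty|\leq(r')^{-1/2}$.

Let $V_0$ be a compactly supported variation of the half-planes with $BV_0=0$. Extend it to a smooth family of variations depending on $(\sigma_0,R)$. We can keep $BV_0=0$ by correcting the normal derivatives, because $(u_j)_j\mapsto\sum u_j$ is onto. Lemma \ref{cell} turns this family into test fields supported in a fixed bounded set of $(\sigma',r')$. The argument of Step 1 gives $\int\ip{u_\infty}{\Delta V_0^\perp}=0$.

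Identify the four half-planes. The permitted test fields $V_0^\perp$ are those with boundary value in $E$ and normal derivative in $E^\perp$. Reflect the $E$-component of $u_\infty$ evenly and its $E^\perp$-component oddly. The result is harmonic on $\R^2$ in the sense of distributions and is bounded by $|r'|^{-1/2}$. The mean value property on large discs gives $u_\infty=0$.

\emph{Step 3: the scale of the handles.} Given any sequence $\sigma_0$, dilate by $1/\tau$ about $\gamma(\sigma_0)$. Then $\tau^{1/2}u$ converges locally to a Jacobi field on a tower, bounded by $(1+\rho)^{-1/2}$. By Proposition \ref{liouville}, it is the normal part of a constant vector. This vector is tangent to all four wings, hence parallel to $e$. So the limit is $\lambda_0\,\ell e^\perp$ for some $\lambda_0\in\R$.

We claim that two sequences $\sigma_0,\sigma_1$ on the same component of $\Gamma$ give the same number, $\lambda_0=\lambda_1$. This is clear if their distance is $O(\tau)$, so suppose that $|\sigma_0-\sigma_1|/\tau\to\infty$. Fix $\eta\in C_c^\infty(-1,1)$ with integral one, and let $\psi$ be the periodic function of mean zero with
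\[
\psi''=\tau^{-1}\eta\Bigl(\frac{\sigma-\sigma_0}{\tau}\Bigr)-\tau^{-1}\eta\Bigl(\frac{\sigma-\sigma_1}{\tau}\Bigr).
\]
Both $\psi$ and $\psi'$ are uniformly bounded. With a cutoff $\chi_1(r)$ equal to $1$ for $r\leq r_0$ and to $0$ near $2r_0$, put
\[
\tilde\psi=\chi_1(\tau\rho)\int\psi'\bigl(\sigma-\chi(\rho)\tau\rho s\bigr)\eta(s)\,ds,\qquad \Psi=\psi Z+\tau\tilde\psi Z_1 .
\]
By \eqref{Z1},
\[
L_\tau\Psi=(\psi'-\tilde\psi)G+\psi''|\nabla\sigma|^2Z+2\tau\nabla^\perp_{\nabla\tilde\psi}Z_1+\tau(\Delta\tilde\psi)Z_1+O(\tau^\infty).
\]
Let $\delta=\sd+\min_i|\sigma-\sigma_i|$. Where $\delta>2\sd$ and $\tau\rho\leq r_0$, the function $\tilde\psi=\psi'$ is locally constant, so the four terms vanish. Elsewhere $\delta$ is comparable to $\sd$, and we use
\[
|\nabla^j\tilde\psi|\leq C\sd^{-j},\qquad |G|+\tau^{-1}|Z|\leq C\tau^{-1}e^{-\rho/2}\leq C\tau\sd^{-2},\qquad|\nabla^\perp Z_1|\leq C\sd^{-1}.
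\]
It follows that $|L_\tau\Psi|\leq C\tau\delta^{-2}$ everywhere. Both $\tau^{-1}\ip{\tau^{1/2}u}{L_\tau\Psi}$ and $\tau^{-1}\ip{Z}{L_\tau\Psi}$ are thus bounded by $C\tau^{1/2}\sd^{-1/2}\delta^{-2}$. The integral of this function over $\{\delta\geq K\tau\}$ is $O(K^{-1/2})$. On the other hand, $\int|\Psi|=O(\tau)$, so
\[
\tau^{-1}\int\ip{\tau^{1/2}u}{L_\tau\Psi}=\tau^{-1/2}\int\ip{L_\tau u}{\Psi}\longrightarrow0 .
\]
Let $\zeta_i(\sigma)$ equal $1$ for $|\sigma-\sigma_i|\leq K\tau$, vanish for $|\sigma-\sigma_i|\geq(K+2\pi)\tau$, and be linear in between. For fixed large $K$, the local convergence near $\sigma_0$ and $\sigma_1$ now gives
\begin{equation}\label{two}
\sum_{i=0,1}\lambda_i\,\tau^{-1}\int\zeta_i\ip{Z}{L_\tau\Psi}=O(K^{-1/2})+o(1).
\end{equation}
By Green's formula, the coefficient of $\lambda_i$ is $-\tau^{-1}\int\omega(Z,\Psi)(\nabla\zeta_i)+o(1)$. This integral extends over two strips, each one period long. Since $\omega(Z,\psi Z)=|Z|^2d\psi$, we have $|\omega(Z,\Psi)|\leq Ce^{-\rho/2}$, so the part with $\rho\geq K-1$ contributes $O(e^{-K/2})$. On the rest of each strip, $\tilde\psi=\psi'$ is constant and
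\[
\omega(Z,\Psi)=\tau\psi'\,\omega(Z,\theta Z+Z_1).
\]
Between the two strips, $\psi'$ jumps by $(-1)^i$. Up to errors of the size allowed in \eqref{two}, the coefficient of $\lambda_i$ is therefore
\[
\frac{(-1)^i}{2\pi}\int_S\omega\bigl(\ell e^\perp,\widehat X_{\sigma_i}^\perp\bigr)(\nabla\theta)\,dA=-(-1)^i\,\frac{\ell^2\kappa}{\pi}.
\]
Here we used Lemma \ref{flux}, after replacing $\theta$ by $t$, which is allowed because $\omega$ is coclosed. By \eqref{spacing}, $\ell^2\kappa$ is a positive constant. Letting $\tau\to0$ and then $K\to\infty$ proves the claim.

Thus, along each component of $\Gamma$, there is a constant $\lambda$ such that $\tau^{1/2}u-\lambda Z\to0$ uniformly on every set $\{\rho\leq K\}$. Since $\tau^{1/2}|u|\leq1$ and $Z$ is decaying, the condition $\tau^{-1}\int\ip{\tau^{1/2}u}{Z}=0$ forces $\lambda=0$. Together with Steps 1 and 2, this gives $\sup\sd^{1/2}|u|\to0$, a contradiction.
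\end{proof}

\subsection{The nonlinear equation}\label{nonlin}
We use H\"older norms for the induced metric divided by $\tau^2$, which has uniformly bounded geometry. Suppose that $L_\tau u-\sum\lambda Z=h$, where $u\perp Z$, $u|_{\partial M}=0$, and the sum runs over the components of $\Gamma$. Pairing with $Z$ gives $|\lambda|\leq C\sup|h|+O(\tau^\infty)\sup|u|$. Proposition \ref{linear} and the Schauder estimates then yield
\[
\|u\|_{C^{2,1/2}}+\sum|\lambda|\leq C\tau^{-1/2}\|h\|_{C^{0,1/2}} .
\]
The operator $(u,\lambda)\mapsto h$ has index zero, so it is invertible.

Consider the equation
\begin{equation}\label{LS}
H\bigl(\Pi(X+u)\bigr)^\perp=\sum\lambda Z,\qquad u\perp Z,\quad u|_{\partial M}=0,
\end{equation}
where $\perp$ on the left is the normal projection of $X$. The left side equals $H(X)+L_\tau u+\mathcal N(u)$. By scaling,
\[
\|\mathcal N(u)-\mathcal N(u')\|\leq C\tau^{-3}(\|u\|+\|u'\|)\|u-u'\|\qquad\text{for }\|u\|,\|u'\|\leq\tau^2 .
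\]
Since $H(X)=O(\tau^\infty)$, the contraction principle gives a unique solution with $\|u\|\leq\tau^4$. It is smooth, it depends smoothly on the parameters $c$, and both $u$ and $\partial_cu$ are $O(\tau^\infty)$.

By uniqueness, the area $\mathfrak a$ of $\Pi(X+u)$ is $2\pi\tau$-periodic in each parameter $c$. So it has a critical point. The normal velocity of these surfaces with respect to $c$ is $Z+O(\tau^\infty)$. By \eqref{LS} and the first variation formula, for each component of $\Gamma$,
\[
\partial_c\mathfrak a=-\lambda\int|Z|^2+O(\tau^\infty)\max|\lambda| .
\]
At a critical point, all the $\lambda$ therefore vanish. Then $\Pi(X+u)$ is a minimal immersion, and we let $M_m$ be its image.

\subsection{Embeddedness and convergence}\label{emb}
Suppose that, along a sequence $m\to\infty$, two distinct points have the same image. Their values of $\sd$ are comparable; let $R$ be one of them. If $R\to0$, their $\sigma$-coordinates differ by $O(R)$. Dilate by $1/R$. According as $R$ is bounded below, $\tau\ll R\ll1$, or $R=O(\tau)$, the parametrizations converge smoothly near both points to $f|_{\Sigma\setminus\partial_1\Sigma}$, to four distinct open half-planes, or to a tower. Each limit is an injective immersion, which is a contradiction. Hence $M_m$ is embedded.

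Properties (2) and (3), and the smooth convergence in (1), hold by construction. The area of $\{\sd\leq\eps\}$ is $O(\eps)$, so the convergence also holds in the sense of varifolds. This proves the Main Theorem.\qed

\subsection{Proof of Corollary \ref{open}}
In the half-space $\{s\geq0\}\times\R^{n-2}$, take four arcs that leave $(1,0)$ as straight segments toward the vertices of a regular tetrahedron centered there. Choose them to be otherwise disjoint and to end as straight segments orthogonal to $\{s=0\}$. Rotating them gives four discs in $\R^n$ with a common boundary circle $\Gamma$, which we place in a chart of the manifold. Choose a metric that is the flat product $d\vartheta^2+ds^2+dx^2$ near $\Gamma$, where $\vartheta$ is the angle of rotation. There the discs are totally geodesic and balanced.

Multiply the metric by $e^{2\phi}$, where $\phi$ is supported away from $\Gamma$, vanishes on the discs, and has gradient $H/2$ along them. The discs become minimal. Now add to $\phi$ a function that equals $K\chi_2\operatorname{dist}^2$ near the discs, where $\chi_2\geq0$ vanishes near $\Gamma$ and equals $1$ outside the flat collar. This adds $4K\int\chi_2|u|^2$ to $Q_\Sigma$, which is then positive definite for large $K$.

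This junction surface persists for all nearby metrics. To see this, complete each normal field $u\in C^{2,1/2}$ with boundary values in $E$, linearly, to a variation $V$. Impose on $\exp_fV$ the equations $H^\perp=0$ and $(\sum\nu_j)^\perp=0$, with the normal projections of $f$ and $\Gamma$. Their linearization is the isomorphism $(L,B)$, so the implicit function theorem applies. Krummel \cite[Theorem A]{Kr} proved that a stationary union of at least three $C^{1,\mu}$ sheets with a common boundary, not all tangent to one plane at any boundary point, is smooth up to that boundary. So the solution is a smooth junction surface.

The positivity of $Q_\Sigma$ persists, and so does the fact that no two conormals are opposite. In particular, the junction surface is paired and nondegenerate, and its tangent cones along $\Gamma$ are not unions of planes. The surface $M_m$ of the Main Theorem is $T/\ft^m$ with its four punctures filled in, which is orientable of genus $m-1$.\qed

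\section{Complete Surfaces and the Hoffman--Osserman Annuli}\label{ends}
\subsection{Proof of Theorem \ref{complete}}
We impose a variational boundary condition at infinity and remove the Killing fields by a penalty. The arguments near $\Gamma$ are unchanged.

\emph{Function spaces.} Let $C^{j,1/2}_{-s}$ be the weighted H\"older space on the ends whose elements are $O(|x|^{-s})$, each derivative gaining a factor $|x|^{-1}$. For $\Lambda\in\R$, let $\cX_\Lambda$ consist of the normal fields that have the form
\[
\beta_i(\log|x|-\Lambda)+w_i,\qquad\beta_i\in P_i^\perp,\quad w_i\in C^{2,1/2}_{-1/2},
\]
on the $i$th end, and let $\cY=C^{0,1/2}_{-5/2}$. On $\Sigma$ we also require the boundary values along $\Gamma$ to lie in $E$. On the ends we identify a normal field with the $P_i^\perp$-valued function of which it is the normal part, and we perturb the graph by adding that function. The minimal surface operator is the Laplacian plus terms of order $|\nabla v|^2|\nabla^2v|$, so it is a smooth map from $\cX_\Lambda$ to $\cY$.

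The operator $(L,B)$ has index zero on $\cX_\Lambda$. Indeed, if the logarithmic terms are replaced by constants, it is the problem of Section \ref{jac} on the conformal compactification of $\Sigma$, and this replacement does not change the index. If $u\in\cX_\Lambda$ and $u'\in\cX_{\Lambda'}$ satisfy $Bu=Bu'=0$, Green's formula reads
\begin{equation}\label{green}
\int\bigl(\ip{Lu}{u'}-\ip{u}{Lu'}\bigr)=2\pi(\Lambda-\Lambda')\sum_i\ip{\beta_i}{\beta_i'} .
\end{equation}
So Jacobi fields belonging to different values of $\Lambda$ have orthogonal vectors $(\beta_i)_i$. For all but finitely many $\Lambda$, every Jacobi field in $\cX_\Lambda$ therefore tends to zero. Fix such a $\Lambda$. By hypothesis, the kernel has a basis $K_1^\perp,\dots,K_p^\perp$, where the $K_a$ are Killing fields. Expanding $K_a^\perp$ on the $i$th end shows that the flow of $K_a$ preserves the affine plane $a_i+\Lambda b_i+P_i$. Hence it preserves the class of ends obtained by adding elements of $\cX_\Lambda$.

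\emph{The functional.} For a surface $M$ with ends in this class and logarithmic coefficients $b_i'$, let $M^R$ be obtained by truncating each end at $|x|=R$, and put
\[
\mathfrak a_0(M)=\lim_{R\to\infty}\Bigl(\operatorname{Area}(M^R)-\pi\sum_i\bigl(R^2+|b_i'|^2(\log R-\Lambda)\bigr)\Bigr).
\]
This is invariant under the flows of the $K_a$. Its first variation is $-\int\ip{H}{V}$, because the boundary term $2\pi\ip{b_i'}{\dot b_i'}(\log R-\Lambda)+o(1)$ cancels the derivative of the subtracted term.

Choose functions $\phi_a\in C_c^\infty(\R^n\setminus\Gamma)$ that vanish on $f(\Sigma)$ and satisfy $\int_\Sigma\ip{\nabla\phi_a}{K_b}=\delta_{ab}$. Take the collar thin enough to miss their supports. Put $F_a(M)=\int_M\phi_a$ and $\mathfrak a=\mathfrak a_0+\frac12\sum F_a^2$. The negative gradient of $\mathfrak a$ is
\[
\widetilde H=H-\sum_aF_a\,(\nabla^\perp\phi_a-\phi_aH).
\]
It vanishes on $\Sigma$, where its linearization is $\widetilde Lu=Lu-\sum_a\bigl(\int\ip{u}{\nabla\phi_a}\bigr)\nabla\phi_a$. Suppose that $u\in\cX_\Lambda$, $\widetilde Lu=0$ and $Bu=0$. Pairing with $K_b^\perp$ gives $\int\ip{u}{\nabla\phi_b}=0$ for all $b$. Then $Lu=0$, and so $u=0$. Thus $(\widetilde L,B)$ is invertible.

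\emph{The construction.} We repeat Sections \ref{approx} and \ref{main} with $\widetilde H$ in place of $H$. The two agree on the collar, and $F_a$ depends only on $X^o$, so Lemmas \ref{cell} and \ref{law} are unaffected. Proposition \ref{formal} follows from the invertibility of $(\widetilde L,B)$, with outer corrections in $\cX_\Lambda$ and errors in $\cY$, together with all weighted derivatives. The linearization $\widetilde L_\tau$ of $\widetilde H$ at the resulting surface is the Hessian of $-\mathfrak a$ up to $O(\tau^\infty)$, so it is symmetric on $\cX_\Lambda$ up to that error.

In Proposition \ref{linear}, we take the suprema over a fixed compact part, and add the $\cX_\Lambda$-norm of $u$ on the ends to the left side and the $\cY$-norm of $\widetilde L_\tau u$ on the ends to the right side. In Step 1 we take $h$ compactly supported. On the ends $\widetilde L_\tau V\to h$ in $\cY$, and the pairing of $\cX_\Lambda$ with $\cY$ is bounded, so again $u_\infty=0$. The norm of $u$ on the ends then tends to zero, by the exterior estimate
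\[
\|u\|_{\cX_\Lambda}\leq C\Bigl(\|\widetilde L_\tau u\|_{\cY}+\sup_{\text{compact annuli}}|u|\Bigr).
\]
For the flat Laplacian this estimate follows by separation of variables, $\beta_i$ being determined by the flux through one circle and the integral of $\Delta u$. It persists for $\widetilde L_\tau$ sufficiently far out. Steps 2 and 3 use only test fields supported in the collar. The argument of Section \ref{nonlin}, applied to the present functional $\mathfrak a$, now yields a surface $M_m$ with $\widetilde H=0$.

Differentiating $\mathfrak a$ at $M_m$ along the flow of $K_b$ gives
\[
\sum_aF_a\int_{M_m}\ip{\nabla^\perp\phi_a-\phi_aH}{K_b}=0 .
\]
The matrix of integrals tends to the identity. So all $F_a$ vanish, and $M_m$ is minimal. Its ends are graphs over the planes $P_i$ that converge in $\cX_\Lambda$ to those of $\Sigma$. Hence $M_m$ is complete and has finite total curvature. The separation condition is open in the $b_i$ and keeps the ends disjoint outside a fixed ball. Inside that ball, Section \ref{emb} applies.\qed

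\subsection{The second variation of the annuli}
Let $\cC$ be given by \eqref{HO}, and write $\zeta=s+i\vartheta$. After a translation in $s$, we may assume $|\bd|=|\bc|$. The normal bundle and the form $Q$ extend to the sphere obtained by adding the two ends. For $\lambda\in\C$, put
\[
V_\lambda=\Re\bigl(\lambda(\bd e^\zeta+\bc e^{-\zeta})\bigr),\qquad u_\lambda=V_\lambda^\perp .
\]
The field $V_\lambda\mp\Re(2\lambda X_\zeta)$ extends smoothly to $s=\pm\infty$. Hence $u_\lambda$ is smooth on the sphere.

\begin{lemma}\label{index}
If $u$ is a normal field of class $H^1$ on the sphere and $Q(u,u_1)=0$, then $Q(u)\geq0$. Equality holds only if $u$ is the normal part of a constant vector.
\end{lemma}
\begin{proof}
The metric of $\cC$ is $\Omega|d\zeta|^2$, where
\[
\Omega=|\bd||\bc|\cosh2s-\Re(\bd\cdot\bar\bc\,e^{2i\vartheta})+\alpha^2/2 .
\]
The Cauchy--Schwarz inequality for the real parts of unit multiples of $\bd$ and $\bc$ gives $|\bd||\bc|\geq|\bd\cdot\bar\bc|+\alpha^2/2$. Hence $\Omega\geq\alpha^2\cosh^2s$, and
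\begin{equation}\label{cosh}
I:=\alpha^4\int\Omega^{-1}\,ds\,d\vartheta\leq4\pi\alpha^2 .
\end{equation}
Equality forces $\bc=\bar\bd$. In that case $\cC$ is a catenoid and $u_i=0$.

For a vector field $V$, put $\mathfrak q(V)=4V_\zeta\cdot X_\zeta$. Then
\[
2|\Xi(V)|^2dA=\frac{|\mathfrak q(V)|^2}{\Omega}\,ds\,d\vartheta,\qquad \mathfrak q(V_\lambda)=-\lambda\alpha^2,\qquad \mathfrak q\bigl(\Re(2\eta X_\zeta)\bigr)=2\Omega\,\partial_\zeta\bar\eta .
\]
Since $V_\lambda$ is harmonic, the polarization of \eqref{EM} gives
\begin{equation}\label{pair}
Q(u_\lambda,u)=\alpha^2\Re\Bigl(\bar\lambda\int\frac{\mathfrak q(u)}{\Omega}\,ds\,d\vartheta\Bigr)
\end{equation}
for compactly supported normal $u$. Here $\mathfrak q(u)=-4u\cdot X_{\zeta\zeta}^\perp$, and $X_{\zeta\zeta}^\perp$ is bounded. So \eqref{pair} extends by density to $H^1$. Now write $u_\lambda=V_\lambda-\Re(2\eta X_\zeta)$. Then $\eta\to\pm\lambda$ as $s\to\pm\infty$, so $\int\partial_\zeta\bar\eta\,ds\,d\vartheta=2\pi\bar\lambda$, and \eqref{pair} gives
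\[
Q(u_\lambda)=-|\lambda|^2I-4\pi\alpha^2\Re(\lambda^2).
\]
Thus $Q(u_1)<0$ and $Q(u_1,u_i)=0$. By \eqref{cosh}, either $Q(u_i)>0$ or $u_i=0$.

Let $u$ be smooth with $Q(u,u_1)=0$. After splitting off a multiple of $u_i$, we may assume that $Q(u,u_i)=0$ as well. By \eqref{pair}, the function $\mathfrak q(u)/\Omega=O(e^{-2|s|})$ has integral zero. Using Fourier series in $\vartheta$, we can therefore solve $2\partial_\zeta\bar\eta=-\mathfrak q(u)/\Omega$ with $\eta=O(e^{-|s|})$. The field $V=u+\Re(2\eta X_\zeta)$ has $\Xi(V)=0$ and converges exponentially in $|s|$ to constants. The divergence in \eqref{EM} integrates to zero, so $Q(u)=\int|dV|^2$. This proves the lemma for smooth $u$.

The inequality extends to $H^1$ by density. If equality holds, then $u$ lies in the null space of $Q$, because $Q(u_1)\neq0$. So $u$ is smooth, and the previous case applies.
\end{proof}

\subsection{Proof of Theorem \ref{annuli}}
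We take $\R^n$ to be the affine span of $\cC$. The curve $\{s=\mathrm{const}\}$ is $\Re(\mathbf ve^{i\vartheta})+\alpha s\,\mathbf e$, where $\mathbf v=\bd e^s+\bar\bc e^{-s}$. It is a nondegenerate ellipse, since
\[
|\mathbf v|^2\geq2|\bd||\bc|+\alpha^2>|\mathbf v\cdot\mathbf v| .
\]
The height of $\cC$ in the direction $\mathbf e$ is $\alpha s$, while that of $P$ is constant. So $\cC$ is embedded and meets $P$ exactly in the chosen ellipse $\Gamma$, with distinct tangent planes. Cutting along $\Gamma$ gives a paired junction surface consisting of one disc and three punctured discs. Its limiting planes are orthogonal to $\mathbf e$, and its logarithmic coefficients are $\alpha\mathbf e$, $0$ and $-\alpha\mathbf e$. Hence its ends are separated.

Let $V$ be a Jacobi field whose normal parts, $u$ on $\cC$ and $v$ on $P$, tend to zero at infinity. They are Lipschitz across $\Gamma$ and extend smoothly across the ends. The conormals come in opposite pairs, so the last sum in \eqref{B} vanishes. Thus \eqref{QSigma} gives
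\[
Q_{\cC}(u,u')+\int_P\ip{\nabla v}{\nabla v'}=0
\]
for every variation whose normal parts $(u',v')$ extend smoothly across the ends.

Apply this to the vector field $x\mapsto x-\ip{x}{\mathbf e}\mathbf e$ of $\R^n$. It is tangent to $P$ and equals $V_1$ on $\cC$. We obtain $Q_{\cC}(u,u_1)=0$, so $Q_{\cC}(u)\geq0$ by Lemma \ref{index}. Applying it to $V$ itself now shows that $Q_{\cC}(u)=0$ and that $v$ is constant. Hence $v=0$ and $u=\mathbf a^\perp$ for a constant vector $\mathbf a$. Since $u$ tends to zero, $\mathbf a\perp\mathbf e$.

Along $\Gamma$, the vector $V$ is tangent to $P$. So $V-\mathbf a$ is orthogonal to $\mathbf e$ as well as tangent to $\cC$, and it is therefore tangent to $\Gamma$. It follows that $\mathbf a$ is tangent to $P$. Thus $V^\perp=\mathbf a^\perp$ on all four sheets, and Theorem \ref{complete} applies.

The resulting surface is $T/\ft^m$ with one puncture filled in. It is orientable, of genus $g=m-1$, and has three ends of multiplicity one. By the Gauss--Bonnet formula, its total curvature is $2\pi(2-2g-6)=-4\pi(g+2)$. For large $g$ it spans $\R^n$, because its limit does.\qed

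\end{document}
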